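\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\Sm}{\mathcal S_\varepsilon}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\numberwithin{equation}{section}

\title{On the Sharp Convergence of Bergman Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how well Bergman geodesics approximate a smooth geodesic in the space of K\"ahler potentials of a polarized manifold. They always converge in $C^4$, up to the endpoints. For every $r>4$ there is a smooth geodesic on $\PP^1$ for which they are unbounded in $C^r$. More precisely, convergence holds in $C^r$ for $r<2+\pi/\Lambda$, where $\Lambda<\pi/2$ is the growth exponent of a Hamiltonian flow attached to the geodesic, and this range is optimal for each positive value of $\Lambda$.

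The proof builds an almost flat $L^2$ metric by solving Dirichlet problems on the leaves of the Monge--Amp\`ere foliation, and compares it with the Bergman geodesic by means of two barriers. The argument is local, so it also applies to a weak geodesic along any tube of regular leaves. For toric data it gives $C^\infty$ convergence and a complete asymptotic expansion.
\end{abstract}

\maketitle

\section{Introduction}

Mabuchi \cite{Ma}, Semmes \cite{Se} and Donaldson \cite{Do} showed that the K\"ahler metrics in a fixed class form an infinite-dimensional symmetric space. When the class is polarized, the finite-dimensional symmetric spaces of Bergman metrics are expected to approximate it, geodesics included. Let $X$ be a compact connected complex manifold of dimension $n$, and let $L$ be a Hermitian line bundle with local weights $\phi$ and curvature $\omega=i\ddb\phi>0$. Set
\[
\HH=\{\psi\in C^\infty(X):\ \omega_\psi=\omega+i\ddb\psi>0\},\qquad S=\{\tau=t+is:\ 0\le t\le1\}.
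\]
We regard functions on $X\times[0,1]$ as functions on $X\times S$ that do not depend on $s$. For a path $\varphi$ in $\HH$, the geodesic equation $\ddot\varphi=\frac12|d\dot\varphi|^2$ is the homogeneous complex Monge--Amp\`ere (HCMA) equation
\begin{equation}\label{hcma}
(i\ddb\Phi)^{n+1}=0,\qquad i\ddb\Phi\ge0\quad\text{on }X\times S,\qquad \Phi=\phi+\varphi .
\end{equation}
Any $\varphi_0,\varphi_1\in\HH$ are joined by a unique weak solution. It is of class $C^{1,1}$ \cite{Ch,CTW}, but need not be smooth \cite{LV,DL}.

Phong and Sturm \cite{PS} recovered the weak geodesic from geodesics of Bergman metrics, and Berndtsson \cite{B2} proved uniform convergence in the adjoint setting; see \cite{DLR} for potentials of finite energy. Song and Zelditch \cite{SZ1,SZ2} asked whether the convergence holds in a stronger topology, above all in $C^2$, where it would control the K\"ahler forms. They proved $C^2$ convergence for toric data. Rubinstein and Zelditch \cite{RZ} extended this to toric harmonic maps, and Feng \cite{Fe} obtained $C^\infty$ convergence for torus-invariant data on abelian varieties. Deleporte and Zelditch \cite{DZ} treat the related initial value problem for analytic data and short time.

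These higher-order results for the endpoint problem all use a torus action to diagonalize the Bergman geodesic. Without symmetry, to our knowledge, $C^2$ convergence has been open even when the geodesic is smooth. At the two endpoints the convergence is $C^\infty$, so one might expect the same along any smooth geodesic. We answer the question for smooth geodesics, and this expectation turns out to be false.

\subsection{Setup and Main Theorem}

On $E_k=H^0(X,L^k)$ consider the Hermitian forms
\[
N_i(f)=\int_X|f|^2e^{-k(\phi+\varphi_i)}\,\frac{\omega_{\varphi_i}^n}{n!},\qquad i=0,1 .
\]
Choose an $N_0$-orthonormal basis $(f_j)$ and real numbers $\lambda_j$ such that $(e^{\lambda_j/2}f_j)$ is $N_1$-orthonormal. Let $N_t$ be the form for which $(e^{t\lambda_j/2}f_j)$ is orthonormal. The \emph{Bergman geodesic} is
\[
\varphi^{(k)}(x,t)=\frac1k\log\Big[\Big(\frac{2\pi}k\Big)^n\sum_je^{t\lambda_j}|f_j(x)|^2e^{-k\phi(x)}\Big].
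\]

By a \emph{smooth geodesic} we mean a solution $\varphi\in C^\infty(X\times[0,1])$ of \eqref{hcma} with $\omega_t:=\omega_{\varphi(\cdot,t)}>0$ for all $t\in[0,1]$. Define $\xi$ by $\iota_\xi\omega_0=\frac12d\dot\varphi(\cdot,0)$, let $\gamma_s$ be its flow, and put
\begin{equation}\label{Lambda}
\Lambda=\limsup_{|s|\to\infty}\frac1{|s|}\log\sup_X\|d\gamma_s\| .
\end{equation}
We read $\pi/0$ as $+\infty$. For non-integer $r$, $C^r$ denotes the H\"older space.

\begin{mthm}\label{A}
\emph{(i)} Let $\varphi$ be a smooth geodesic on any polarized manifold. Then $\Lambda<\pi/2$. For $0<\beta<\pi/\Lambda$, $r\ge0$ and large $k$,
\begin{equation}\label{rate}
\|\varphi^{(k)}-\varphi\|_{C^r(X\times[0,1])}\le C\,k^{-1+(r-\beta)_+/2}.
\end{equation}
Hence $\varphi^{(k)}\to\varphi$ in $C^r$ for all $r<2+\pi/\Lambda$. In particular the convergence always holds in $C^4$, and it holds in $C^2$ at the rate $1/k$.

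\emph{(ii)} For every $\lambda\in(0,\pi/2)$ there is a smooth geodesic on $(\PP^1,\mathcal O(1))$ with $\Lambda=\lambda$ such that $\varphi^{(k)}(\cdot,\frac12)$ is unbounded in $C^r(\PP^1)$ for every $r>2+\pi/\lambda$.
\end{mthm}

Thus $4$ is the best exponent valid for all smooth geodesics. Products with a constant geodesic give examples as in (ii) in every dimension. We do not decide the borderline case $r=2+\pi/\Lambda$.

\subsection{Strategy of the Proof}

The method comes from Yao's local regularity theorem for the HCMA equation over the disc \cite{Y}. There a candidate solution is built on a family of holomorphic discs, from linear boundary problems that lose H\"older regularity in the parameter. A barrier extends the candidate to a global subsolution, and the maximum principle along the discs gives the opposite inequality. No regularity is needed away from the discs. We apply this scheme to $N_t$, which solves a matrix analogue of \eqref{hcma}: it is a flat metric on $E_k\times S$.

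\smallskip\noindent\textit{Step 1. Construction along the leaves.}
We look for an almost flat metric of the form
\begin{equation}\label{Gu}
G_t(f)=\int_X|f|^2e^{-k\Phi-u}\,\frac{\omega_t^n}{n!}.
\end{equation}
The curvature of such metrics was computed by Berndtsson \cite{B1}, and its asymptotics were studied by Berndtsson \cite{B2} and by Ma and Zhang \cite{MZ}. We derive a local version in which $u$ may depend on $k$ and be rough. Flatness then becomes a hierarchy of Dirichlet problems on the leaves of the Monge--Amp\`ere foliation. The leaves are strips. Their Green function decays like $e^{-\pi|s|}$, while $\beta$ transverse derivatives grow like $e^{\beta\Lambda|s|}$. This produces the number $\pi/\Lambda$.

\begin{mthm}[see Theorem \ref{compare}]\label{B}
Let $\varphi$ be a smooth geodesic and $0<\beta<\pi/\Lambda$. There are smooth, uniformly bounded functions $u=u^{(k)}$, vanishing at $t=0,1$, for which the forms \eqref{Gu} satisfy
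\[
e^{-Ck^{-\beta/2}}G_t\le N_t\le e^{Ck^{-\beta/2}}G_t,\qquad 0\le t\le1 .
\]
\end{mthm}

\smallskip\noindent\textit{Step 2. Barriers and comparison.}
Now let $\varphi$ be the weak geodesic between arbitrary $\varphi_0,\varphi_1\in\HH$. Let $\UU\subset X\times[0,1]$ be the largest relatively open set on which $\varphi$ is smooth and $\omega_t>0$. A \emph{regular tube} is a nonempty set $\TT=\{\chi_0>0\}$, where $\chi_0\ge0$ is smooth, has compact support in $\UU$, and is constant on the leaves. Its exponent $\Lambda$ is defined by \eqref{Lambda}, with the supremum taken over the slice of $\TT$ at $t=0$. For a smooth geodesic, $X\times[0,1]$ is itself a regular tube.

We extend the weight of Step 1 from the tube in two ways. Gluing it to a strictly plurisubharmonic barrier gives a global metric of almost nonnegative curvature. Integrating only over the leaves of the tube gives one of almost nonpositive curvature. These two metrics enclose $N_t$, and their weights agree on a smaller tube.

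\begin{mthm}[see Section \ref{proofC}]\label{C}
Let $\TT$ be a regular tube of a weak geodesic. Then $\Lambda<\pi/2$. For $0<\beta<\pi/\Lambda$ there are functions $v_j\in C^{\beta-2j}_{\rm loc}(\TT)$ such that, locally uniformly on $\TT$,
\begin{equation}\label{expansion}
\varphi^{(k)}=\varphi+\sum_{0\le2j<\beta}k^{-1-j}v_j+O(k^{-1-\beta/2}).
\end{equation}
The estimate \eqref{rate} holds on compact subsets of $\TT$. On each leaf, $v_0$ is the bounded solution of $\LL v_0=\frac12|\mu|^2$ with zero boundary values, where $\LL$ and $\mu$ are defined in \eqref{defs}.
\end{mthm}

\smallskip\noindent\textit{Step 3. Optimality.}
We construct a smooth geodesic whose flow has a saddle, at which $v_0$ has no H\"older regularity beyond $\pi/\Lambda$. Critical points are also the source of the obstructions in \cite{LV,Hu}. In those papers the geodesic is singular; here only its first quantum correction is.

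Section 2 fixes notation. Section 3 treats the linear problem on the leaves, and Section 4 constructs the weight $u$. Section 5 contains the barriers. Section 6 proves Theorems \ref{A} and \ref{C} and gives applications.

\section{Notations and Norms}

Latin indices refer to coordinates on $X$ and are summed when repeated. Derivatives along $X$ are called \emph{spatial}. Constants do not depend on $k$, which is always large. On $\UU$ put $g_{j\bar l}=\Phi_{j\bar l}$ and
\begin{equation}\label{defs}
V^j=-g^{j\bar l}\Phi_{\tau\bar l},\qquad Z=\partial_\tau+V^j\partial_j,\qquad \LL=\bar ZZ,\qquad \mu^j_{\bar l}=\partial_{\bar l}V^j .
\end{equation}
By \eqref{hcma}, $Z$ and $\bar Z$ span the kernel of the closed form $\ddb\Phi$. The bracket $[Z,\bar Z]$ is spatial and lies in this kernel, so it vanishes. Thus $Z$ is tangent to a foliation by holomorphic curves parametrized by $\tau$, and $\LL F=\ddb F(Z,\bar Z)$; see \cite{Se,Do}. Differentiating $Z\Phi_{\bar l}=0$ and $\bar ZV^j=0$ gives
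\begin{equation}\label{ids}
Zg_{j\bar l}=-(\partial_jV^i)g_{i\bar l},\qquad g_{i\bar l}\mu^i_{\bar m}=g_{i\bar m}\mu^i_{\bar l},\qquad \bar Z\mu^j_{\bar m}=-\overline{\partial_mV^l}\,\mu^j_{\bar l},
\end{equation}
and
\begin{equation}\label{logdet}
\LL\log\det g=-\bar Z\partial_jV^j=\mu^j_{\bar l}\overline{\mu^l_{\bar j}}=|\mu|^2 .
\end{equation}

Fix a regular tube $\TT$, with slice $T$ at $t=0$. The real and imaginary parts of $Z$ preserve $\chi_0$. Hence the leaf through $x\in T$ is a graph $\tau\mapsto z_\tau(x)$ over all of $S$, with $z_0(x)=x$ and $z_{t+is}=z_t\circ\gamma_s$. We use $(x,t)\mapsto(z_t(x),t)$ as \emph{foliated coordinates} on $\TT$. In these coordinates a function $F$ restricts to the leaf of $x$ as $F(\gamma_sx,t)$, and
\[
\bar Z=\tfrac12(\partial_t+i\xi),\qquad \LL=\tfrac14(\partial_t^2+\xi^2).
\]
For non-integer $\rho>0$, let $\mathcal C^\rho$ be the space of functions $v$ with compact support in $\TT$ such that, in foliated coordinates, every $\partial_t^a\xi^bv$ is continuous and bounded in $C^\rho(X)$ uniformly in $t$. This is an algebra, it is contained in $C^\rho(\TT)$, and it is stable under $Z$ and $\bar Z$. For $\rho>1$, spatial derivatives map it to $\mathcal C^{\rho-1}$.

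Fix a nonempty compact set $\KK\subset\TT$. Choose cutoffs $\chi_1,\chi_2,\chi_3$ that are functions of $\chi_0$, take values in $[0,1]$, and have compact support in $\TT$. We require $\chi_1=1$ near $\KK$ and $\chi_{i+1}=1$ near $\supp\chi_i$. Using the profile $e^{-1/x}$, we also arrange that $\theta=1-\chi_1$ satisfies
\begin{equation}\label{flat}
|\nabla^a\theta|\le C_{a,\nu}\,\theta^{1-\nu}\qquad(a\ge0,\ 0<\nu<1).
\end{equation}
When $\TT=X\times[0,1]$, all three cutoffs are taken to be $1$.

Given $0<\beta<\pi/\Lambda$, fix a non-integer $\rho\in(\beta,\pi/\Lambda)$. Define $\eta$ by $(1-\eta)\rho=\beta$, fix an integer $M\ge\beta/(2\eta)$, and put
\begin{equation}\label{scales}
h=k^{-1/2},\qquad\varepsilon=h^{1-\eta},\qquad\text{so that}\qquad (h/\varepsilon)^{2M}\le h^\beta=\varepsilon^\rho .
\end{equation}

For a Hermitian form $G$ on a space of holomorphic sections, let $K_G(x)=\sup_f|f(x)|^2/G(f)$. Besides H\"ormander's $L^2$ estimate, we use two standard facts about Bergman kernels.

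\smallskip\noindent\textbf{(B1)} \cite{BBS}, \cite[Theorem 4.1.1]{MM}. Let $\psi$ and $u$ range over a bounded set of $C^\infty$ real functions on the closed unit ball of $\CC^n$, with $(\psi_{j\bar l})\ge cI$. Let $G$ be the squared $L^2$ norm for $e^{-p\psi-u}(i\ddb\psi)^n/n!$ on a concentric ball of fixed radius. Then for every $m_0$, uniformly as $p\to\infty$,
\[
\log K_G(0)=n\log\frac p{2\pi}+p\psi(0)+u(0)+\sum_{1\le m<m_0}p^{-m}c_m+O(p^{-m_0}).
\]
Here $c_m$ does not depend on the radius. It is a universal polynomial in the covariant derivatives of $\ddb u$ and of the curvature of $i\ddb\psi$. Each monomial contains $2m$ derivatives, the curvature counting as two.

\smallskip\noindent\textbf{(B2)} \cite{MM2}. The section $e_x=\sum_j\overline{f_j(x)}f_j$ satisfies
\[
|e_x(y)|^2e^{-k\Phi(x,0)-k\Phi(y,0)}\le Ck^{2n}e^{-c_0d(x,y)/h}.
\]

\section{The Linear Problem along the Leaves}

\subsection{Growth of the flow}
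The next lemma is analogous to the Lempert--Sz\H{o}ke bound on the radius of a Grauert tube \cite{LS}. Strict inequality comes from a device of Datko \cite{Da}.

\begin{lem}\label{growth}
Every regular tube has $\Lambda<\pi/2$.
\end{lem}

\begin{proof}
Let $v\ne0$ be a real tangent vector to $T$. Let $Y$ be the $(1,0)$-part of $dz_\tau(v)$, and put $p=|Y|_g^2$ and $U^j=\mu^j_{\bar l}\bar Y^l$. Linearizing the equation of the leaves gives $\bar ZY^j=0$ and $ZY^j=Y^i\partial_iV^j+U^j$. By \eqref{ids},
\[
Zp=g_{j\bar l}U^j\bar Y^l,\qquad \bar Z(g_{j\bar l}\bar Y^l)=g_{j\bar l}\bar U^l,\qquad \bar ZU^j=\mu^j_{\bar l}\bar U^l .
\]
The symmetry of $\mu$ then gives $\LL p=2|U|^2$, while $|Zp|^2\le p|U|^2$. Hence $\LL(1/p)\le0$.

A positive superharmonic function dominates the Poisson integral of its boundary values. The Poisson kernel of $S$ at $\tau=\frac12$ is $1/(2\cosh\pi s)$ on each boundary line. Therefore
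\[
c|v|^{-2}\le F(v):=\int_0^\infty e^{-\pi s}|d\gamma_sv|^{-2}\,ds\le C|v|^{-2},
\]
where the lower bound comes from $0\le s\le1$. The function $m(s)=e^{-\pi s}F(d\gamma_sv)$ satisfies $m'(s)=-e^{-\pi s}|d\gamma_sv|^{-2}\le-m(s)/C$. It follows that $|d\gamma_sv|^{-2}\le C'e^{(\pi-1/C)s}|v|^{-2}$ for $s\ge0$. Thus $\|d\gamma_{-s}\|^2\le C'e^{(\pi-1/C)s}$ on $T$. The same argument applies with time reversed.
\end{proof}

\subsection{Loss of regularity and smoothing}
Let $\GG v$ be the function that solves $\LL\GG v=v$ on each leaf, is bounded, and vanishes at $t=0,1$. Weighted estimates on strips are used for the geodesic equation itself in \cite{CFH}.

\begin{lem}\label{green}
If $\rho'>0$ is not an integer and $\rho'\Lambda<\pi$, then $\GG$ maps $\mathcal C^{\rho'}$ to itself.
\end{lem}

\begin{proof}
Take $\Lambda'>\Lambda$ with $\rho'\Lambda'<\pi$, and $s_0>0$ with $\|d\gamma_{\pm s_0}\|\le e^{\Lambda's_0}$ on $T$. For $v$ supported in $T$, write $\|v\|_m=\max_{a\le m}\sup|\nabla^av|$. The chain rule gives
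\[
\|v\circ\gamma_{\pm s_0}\|_m\le e^{m\Lambda's_0}\|v\|_m+C\|v\|_{m-1}.
\]
By iteration and induction on $m$, $\|v\circ\gamma_s\|_m\le Ce^{m\Lambda'|s|}\|v\|_m$. We interpolate these bounds for the operator $v\mapsto(\chi v)\circ\gamma_s$, where $\chi$ is an invariant cutoff. This gives $\|v\circ\gamma_s\|_{C^{\rho'}}\le Ce^{\rho'\Lambda'|s|}\|v\|_{C^{\rho'}}$ for $v$ supported in a fixed compact subset of $T$.

In foliated coordinates,
\[
\GG v(x,t)=\int_\RR\int_0^1\Gamma(t,t',s)\,v(\gamma_sx,t')\,dt'\,ds ,
\]
where $\Gamma$ is the Green function of the strip. For $a<\pi$, the function $(|\Gamma|+|\partial_t\Gamma|)e^{a|s|}$ is integrable, uniformly in $t$. So $\GG v$ and $\partial_t\GG v$ are bounded in $C^{\rho'}(X)$. The other derivatives are controlled by $\xi\GG=\GG\xi$ and $\partial_t^2\GG v=4v-\xi^2\GG v$.
\end{proof}

\begin{lem}\label{smooth}
There are real linear operators $\Sm$, acting at fixed $t$, with the following property. Let $v\in\mathcal C^{\rho'}$ with $\rho'\le\rho$, and let $A$ be any word in $Z,\bar Z$. Then $\Sm v$ is smooth, and uniformly in $t$,
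\[
\|A(\Sm v-v)\|_{C^a(X)}\le C\varepsilon^{\rho'-a}\quad(a<\rho'),\qquad \|A\Sm v\|_{C^a(X)}\le C\varepsilon^{\rho'-a}\quad(a>\rho').
\]
\end{lem}

\begin{proof}
Let $J_\varepsilon$ be the usual smoothing operator on $X$ at scale $\varepsilon$, built from a compactly supported kernel with enough vanishing moments. It satisfies both estimates when $A$ is the identity. Take $\varpi\in C_c^\infty(\RR)$ with integral $1$, and set, in foliated coordinates,
\[
\Sm=\int\varpi(s)\,\gamma_{-s}^*J_\varepsilon\gamma_s^*\,ds .
\]
This operator commutes with $\partial_t$. Its commutator with $\xi$ is given by the same formula with $\varpi'$ in place of $\varpi$. The same holds for $\Sm-I$, with $J_\varepsilon-I$ in place of $J_\varepsilon$. Moving $A$ to the right proves the lemma.
\end{proof}

\section{Existence of an Almost Flat Weight}

\subsection{Two bounds for the curvature}
Let $\Psi$ be a smooth weight on $L^k\otimes K_X^{-1}$, depending on $\tau$. Then $|f|^2e^{-\Psi}$ is a density on $X$, and $G_\tau(f)=\int|f|^2e^{-\Psi}$ is a metric on the trivial bundle with fibre $E_k$. Its curvature form $\Theta$ is normalized by
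\[
\partial_\tau\partial_{\bar\tau}G(f)=G(\nabla_\tau f)-\Theta(f)
\]
for holomorphic $f(\tau)$.

Fix $\tau$ and $f\in E_k$, and write $\delta_j=e^\Psi\partial_je^{-\Psi}$. For a smooth $L^k$-valued $(1,0)$ vector field $\alpha$ on $X$, put
\[
\tilde\alpha=f\partial_\tau+\alpha,\qquad \sigma^j_{\bar l}=\partial_{\bar l}\alpha^j,\qquad w=-\Psi_\tau f+\delta_j\alpha^j,
\]
\[
\mathcal I=\ddb\Psi(\tilde\alpha,\bar{\tilde\alpha})+\sigma^j_{\bar l}\overline{\sigma^l_{\bar j}} .
\]
If $(\Psi_{j\bar l})>0$, let $|\cdot|_\Psi$ be the corresponding norm on forms, and put $W^j=-\Psi^{j\bar l}\Psi_{\tau\bar l}$ and $c(\Psi)=\Psi_{\tau\bar\tau}-|\bar\partial\Psi_\tau|_\Psi^2$. For $\alpha=0$, the lower bound below is Berndtsson's positivity theorem \cite{B1}.

\begin{lem}\label{curv}
We have $\Theta(f)\le\int\mathcal Ie^{-\Psi}$. If $(\Psi_{j\bar l})>0$, then also $\Theta(f)\ge\int\mathcal Je^{-\Psi}$, where $\mathcal J=\mathcal I-|\bar\partial w|_\Psi^2$. Moreover,
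\begin{equation}\label{J}
\mathcal J=c(\Psi)|f|^2+\sigma^j_{\bar l}\overline{\sigma^l_{\bar j}}+2\re\Big((\alpha-Wf)^l\,\overline{\delta_j\sigma^j_{\bar l}}\Big)-|\delta_j\sigma^j|_\Psi^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $P$ be the orthogonal projection onto $E_k$. The constant section $f$ has $\nabla_\tau f=-P(\Psi_\tau f)$, and this equals $Pw$ because $\delta_j\alpha^j\perp E_k$. Hence
\[
\Theta(f)=\int(\Psi_{\tau\bar\tau}-|\Psi_\tau|^2)|f|^2e^{-\Psi}+\|w\|^2-\|w-Pw\|^2 .
\]
Expand $\|w\|^2$ and integrate by parts, using $[\partial_{\bar l},\delta_j]=-\Psi_{j\bar l}$. The first two terms add up to $\int\mathcal Ie^{-\Psi}$. The two bounds follow, the second from H\"ormander's estimate $\|w-Pw\|^2\le\int|\bar\partial w|^2_\Psi e^{-\Psi}$. Formula \eqref{J} follows from
\[
\partial_{\bar l}w=-\Psi_{j\bar l}(\alpha-Wf)^j+\delta_j\sigma^j_{\bar l}
\]
and
\[
\ddb\Psi(\tilde\alpha,\bar{\tilde\alpha})=c(\Psi)|f|^2+\Psi_{j\bar l}(\alpha-Wf)^j\overline{(\alpha-Wf)^l}. \qedhere
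\]
\end{proof}

\subsection{Jet expressions}
We now choose $\alpha$ so that the two bounds nearly agree. In this subsection we work locally on $\UU$, with an arbitrary smooth real function $u$ and with
\begin{equation}\label{Psi}
\Psi=k\Phi+u-\log\det g ,
\end{equation}
which is the weight of \eqref{Gu}. Let $\nabla$ be the spatial Chern connection of $e^{-k\Phi-u}$, coupled with the Levi-Civita connection of $\omega_t$. Let $\nabla'$ be its $(1,0)$-part. Then $\delta_j\alpha^j=\nabla_j\alpha^j$, the tensors $(\nabla')^pf$ are symmetric, and
\begin{equation}\label{comm}
[h\nabla_{\bar l},h\nabla_j]=-g_{j\bar l}-h^2u_{j\bar l}+h^2(\text{curvature of }\omega_t).
\end{equation}

A \emph{coefficient of weight $m$} is a tensor that is polynomial in the spatial derivatives of positive order of $u$, $Zu$ and $\bar Zu$, with at most $m$ spatial derivatives in each monomial. The polynomial itself is smooth on $\UU$ and independent of $k$. A \emph{jet expression} is a finite sum
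\[
\sum_{m,p} h^m\,a_{m,p}\cdot(h\nabla')^pf ,
\]
where $a_{m,p}$ has weight $m$ and is symmetric in the contracted indices. It is \emph{odd} if $m+p$ is odd in every term. The jets of a local holomorphic $f$ at a point are arbitrary, and $h$ takes infinitely many values. So an identity between jet expressions holds coefficient by coefficient.

The \emph{order} of a jet expression is the least $m$ that occurs, and its \emph{symbol} is the polynomial $\sum_pa_{m,p}\cdot\zeta^p$ for that $m$. By \eqref{comm}, the operators $h\nabla_j$ and $h\nabla_{\bar l}$ preserve jet expressions and do not lower the order. In a unitary frame they act on symbols as $\zeta_j$ and $-\partial/\partial\zeta_l$.

Let $a$ be any smooth tensor with compact support, and consider
\[
\int a\cdot(h\nabla')^pf\;\overline{(h\nabla')^{p'}f}\;e^{-\Psi}.
\]
Integrate by parts until no derivative is left on $\bar f$, and use \eqref{comm} to remove the $(0,1)$-derivatives that land on $f$. Then integrate the remaining $(1,0)$-derivatives by parts; they annihilate $\bar f$. The result is exactly $\int q|f|^2e^{-\Psi}$. We call $\re q$ the \emph{reduction} of the integrand.

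The function $q$ is given by a local formula that is linear in $a$. It is a finite sum of terms $h^mc\cdot(h\nabla)^ia$, where $c$ has weight $m$ and $m+i\equiv p+p'\pmod2$. The term with $m=i=0$ pairs the two symbols by the rule $\langle\zeta^I,\zeta^J\rangle=I!\,\delta_{IJ}$.

Finally, we call a finite sum $R(u)=\sum_{m\ge0}k^{-m}R_m(u)$ \emph{admissible} if each $R_m$ is a real scalar coefficient of weight $2m$.

\begin{lem}\label{formal}
There is a vector-valued jet expression $Df$ such that, for $\alpha=Vf+hDf$:
\begin{itemize}
\item[(i)] $h\bar\partial w$ is a jet expression of order at least $M$;
\item[(ii)] the reduction of $\mathcal I$ is $\LL u-Q(u)$, where $Q$ is admissible and $Q_0=\frac12|\mu|^2$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\kappa_{\bar l}=\ddb\Psi(Z,\partial_{\bar l})$. The term $k\Phi$ does not contribute, and $u$ contributes $\partial_{\bar l}(Zu)-\mu^j_{\bar l}u_j$. So $\kappa$ has weight $1$. For $D=0$,
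\[
h\partial_{\bar l}w=-h\kappa_{\bar l}f+h\nabla_j(\mu^j_{\bar l}f),
\]
which is odd and whose part of order $0$ is $\mu^j_{\bar l}\zeta_j$.

Suppose that $h\bar\partial w$ is odd and has order $m$, with symbol $e_l(\zeta)$. Since $\bar\partial^2=0$, we have $\partial e_l/\partial\zeta_j=\partial e_j/\partial\zeta_l$. Hence $d(\zeta)=\int_0^1e(a\zeta)\,da$ satisfies $\partial(\zeta\cdot d)/\partial\zeta_l=e_l$. Add to $Df$ the odd expression $h^md(h\nabla')f$. This changes $w$ by an expression with symbol $\zeta\cdot d$, and so it cancels the terms of order $m$ in $h\bar\partial w$. The construction does not depend on the frame. After at most $M$ steps we obtain (i), with $D$ odd and with part of order $0$ equal to $\frac12\mu\zeta$.

By \eqref{logdet},
\[
\mathcal I=(\LL u-|\mu|^2)|f|^2+2\re\big(h\kappa_{\bar l}f\,\overline{(Df)^l}\big)+h^2\Psi_{j\bar l}(Df)^j\overline{(Df)^l}+\sigma^j_{\bar l}\overline{\sigma^l_{\bar j}},
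\]
where $\sigma=\mu f+h\bar\partial Df$. By parity, the reduction contains only even powers of $h$, so $Q$ is admissible. The part of $\sigma$ of order $0$ is $\frac12\mu$. The last two terms therefore contribute $\frac14|\mu|^2$ each at order $0$, and $Q_0=\frac12|\mu|^2$.
\end{proof}

\subsection{Solution of the hierarchy}

\begin{thm}\label{weight}
There are real functions $u_j\in\mathcal C^{\rho-2j}$, $0\le2j<\rho$, vanishing at $t=0,1$, with $u_0=\GG(\frac12\chi_2|\mu|^2)$, such that $u=\sum_jk^{-j}\Sm u_j$ has the following properties.
\begin{itemize}
\item[(a)] $u=\sum_jk^{-j}u_j+O(h^\beta)$, and $|\nabla^au|+|\nabla^aZu|\le C_a\varepsilon^{-a}$ for all $a\ge0$.
\item[(b)] If $R$ is admissible, then $R(u)=\sum_{2j<\rho}k^{-j}R^{[j]}+O(h^\beta)$ on $\TT$, where $R^{[j]}\in C^{\rho-2j}$ is independent of $k$.
\item[(c)] $\LL u-Q(u)=O(h^\beta)$ on $\supp\chi_1$.
\end{itemize}
\end{thm}

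\begin{proof}
Let $R^{[j]}$ be the coefficient of $k^{-j}$ in the formal expansion of $R(\sum_ik^{-i}u_i)$. Up to smooth factors, its monomials have the form
\begin{equation}\label{mono}
\prod_p\nabla^{a_p}A_pu_{i_p},\qquad A_p\in\{1,Z,\bar Z\},\quad a_p\ge1,\quad\sum_p(a_p+2i_p)\le2j .
\end{equation}
So $R^{[j]}$ involves only $u_0,\dots,u_{j-1}$, and $\chi_2R^{[j]}\in\mathcal C^{\rho-2j}$ when $2j<\rho$. By Lemma \ref{green} we may define recursively $u_j=\GG(\chi_2Q^{[j]})$. Part (a) follows from Lemma \ref{smooth} and $h\le\varepsilon$.

The expression $R(u)$ is a finite sum of terms $h^{2j}$ times a monomial \eqref{mono} in the functions $\Sm u_i$. If $2j<\rho$, removing $\Sm$ changes such a term by $O(h^{2j}\varepsilon^{\rho-2j})$. If $2j>\rho$, the term is itself $O(h^{2j}\varepsilon^{\rho-2j})$, because $\sum_p(a_p+2i_p-\rho)_+\le2j-\rho$. In both cases the error is $O(\varepsilon^\rho)=O(h^\beta)$, which proves (b). Similarly $\LL u=\sum_jk^{-j}\chi_2Q^{[j]}+O(h^\beta)$, and (c) follows from (b).
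\end{proof}

\section{Construction of Barriers and Comparison}

\subsection{Local construction}
For a large constant $A$, the weight
\[
\underline\Phi=\phi+(1-t)\varphi_0+t\varphi_1-At(1-t)
\]
is strictly plurisubharmonic on $X\times S$. It has the same boundary values as $\Phi$, so $\underline\Phi\le\Phi$. Let $\underline g$ be its spatial complex Hessian, and put
\[
\Psi_\infty=(k-k_0)\Phi+k_0\underline\Phi-\log\det\underline g .
\]
Given $B\ge1$, we choose $k_0$ so that, for all $k\ge k_0$,
\begin{equation}\label{strict}
i\ddb\Psi_\infty\ge B(\omega+i\,d\tau\wedge d\bar\tau).
\end{equation}
On $\UU$ the weight $\Psi_\infty$ has the form \eqref{Psi}, with $u$ replaced by
\[
b^+=k_0(\underline\Phi-\Phi)+\log(\det g/\det\underline g).
\]
By \eqref{logdet} and \eqref{strict}, $\LL b^+\ge B$. We also put $b^-=2Bt(1-t)$, so that $\LL b^-=-B$. Both barriers are independent of $k$ and vanish at $t=0,1$. With $u$ as in Theorem \ref{weight}, set
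\[
u^\pm=\chi_1u+\theta b^\pm .
\]
These functions satisfy the derivative bounds in Theorem \ref{weight}(a). Below, $C_1$ denotes constants that do not depend on $B$, while the constant $C$ and the lower bound on $k$ may depend on $B$.

\begin{lem}\label{sign}
On $\supp\chi_2$ we have $\pm\big(\LL u^\pm-Q(u^\pm)\big)\ge(B-C_1)\theta-Ch^\beta$.
\end{lem}

\begin{proof}
Since $\chi_1$ is constant on the leaves,
\[
\LL u^\pm-Q(u^\pm)=\chi_1\big(\LL u-Q(u)\big)+\theta\big(\LL b^\pm-Q(u)\big)+Q(u)-Q(u^\pm).
\]
The first term is $O(h^\beta)$, and $Q(u)=\frac12|\mu|^2+o(1)$. We have $u^\pm-u=\theta(b^\pm-u)$, and $Q_0$ does not depend on $u$. So \eqref{flat} and Theorem \ref{weight}(a) give
\[
|Q(u)-Q(u^\pm)|\le C_\nu(h/\varepsilon)^2\theta^{1-\nu}\le\theta+(C_\nu h^{2\eta})^{1/\nu}.
\]
It remains to take $\nu$ small.
\end{proof}

\subsection{Patching and global comparison}
On $\TT$ let $\Psi^\pm$ be the weight \eqref{Psi} with $u^\pm$ in place of $u$. We extend $\Psi^+$ by $\Psi_\infty$ outside $\supp\chi_1$, and define
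\[
G^+_t(f)=\int_X|f|^2e^{-\Psi^+},\qquad G^-_t(f)=\int_X|f|^2\chi_3^4\,e^{-\Psi^-}.
\]
The form $G_t^-$ is positive definite by unique continuation. At $t=0,1$ we have $G_t^-\le N_t=G_t^+$.

\begin{thm}\label{compare}
If $B$ is large enough, then for all large $k$ and all $t\in[0,1]$,
\[
e^{-Ch^\beta}G^-_t\le N_t\le e^{Ch^\beta}G_t^+ .
\]
\end{thm}

\begin{proof}
In each of the first two steps, $D$ and the reduction are formed with the corresponding function $u^\pm$.

\smallskip\noindent\textit{Step 1. The curvature of $G^-$ is at most $Ch^\beta G^-$.}
Take $\alpha=Vf+\chi_2hDf$, and apply the upper bound of Lemma \ref{curv} to the weight $\Psi^--4\log\chi_3$. Its proof remains valid, because the factor $\chi_3^4$ makes all the integrands, and all the vector fields used in the integrations by parts, smooth and compactly supported. Where $d\chi_3\ne0$ we have $\tilde\alpha=fZ$. Since $\LL\log\chi_3=0$, the term $\log\chi_3$ does not contribute to $\mathcal I$.

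By \eqref{logdet}, $\mathcal I-(\LL u^-)|f|^2$ is supported in $\supp\chi_2$, near which $\chi_3=1$. Reducing this difference gives
\[
\Theta(f)\le\int q^-|f|^2\chi_3^4e^{-\Psi^-}.
\]
In the interior of $\{\chi_2=1\}$ we have $q^-=\LL u^--Q(u^-)$, and Lemma \ref{sign} applies. Elsewhere $u^-=b^-$, and the coefficients of $\mathcal I-(\LL u^-)|f|^2$ converge in $C^\infty$, as $k\to\infty$, to limits that do not involve $b^-$. So $q^-\le-B+C_1$ there. For large $B$ we get $q^-\le Ch^\beta$ everywhere.

\smallskip\noindent\textit{Step 2. The curvature of $G^+$ is at least $-Ch^\beta G^+$, after smoothing.}
Away from $\UU$ the weight $\Psi^+$ need not be smooth. Fix $k$ and a small $\nu>0$, and work over the open annulus $\{0<t<1\}/i\mathbb Z$. Outside $\supp\chi_1$, Richberg's theorem \cite{Ri} gives a smooth strictly plurisubharmonic weight $\Psi'$ with $|\Psi'-\Psi^+|<\nu$. Take a regularized maximum of $\Psi'-3\nu$ and $\Psi^+-6\nu(1-\chi_3)$. It equals $\Psi^+$ where $\chi_3=1$, and it equals $\Psi'-3\nu$ near $\{\chi_3=0\}$. So it defines a smooth weight $\Psi$ within $6\nu$ of $\Psi^+$. By \eqref{strict}, $\Psi$ is strictly plurisubharmonic outside $\supp\chi_1$. On $\supp\chi_1$ we have $\Psi_{j\bar l}=kg_{j\bar l}+O(\varepsilon^{-2})>0$.

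Apply the lower bound of Lemma \ref{curv} to $\Psi$, with $\alpha=\chi_2(Vf+hDf)$. In \eqref{J} write
\[
\alpha-Wf=-(1-\chi_2)Vf+(V-W)f+\chi_2hDf .
\]
We integrate the contribution of the first summand by parts. It becomes
\[
2\re\Big(\partial_{\bar j}\big((1-\chi_2)V^l\big)f\,\overline{\sigma^j_{\bar l}}\Big),
\]
and nothing changes in the interior of $\{\chi_2=1\}$. All terms other than $c(\Psi)|f|^2$ are supported in $\supp\chi_2$. Reducing them gives $\Theta(f)\ge\int q^+|f|^2e^{-\Psi}$. We estimate $q^+$ in three regions.
\begin{itemize}
\item In the interior of $\{\chi_2=1\}$ the integrand is $\mathcal I-|\bar\partial w|_\Psi^2$. By Lemma \ref{formal}(i), the coefficients of $|\bar\partial w|^2_\Psi$ and all their $h\nabla$-derivatives are $O((h/\varepsilon)^{2M})$. Hence $q^+=\LL u^+-Q(u^+)+O(h^\beta)$, and Lemma \ref{sign} applies.
\item On the rest of $\supp\chi_2$ we have $\Psi=\Psi_\infty$, so $c(\Psi)\ge B$. Moreover $V-W=O(h^2)$ and $h^2\Psi_{j\bar l}\to g_{j\bar l}$ in $C^\infty$, while $\sigma$ and $h\delta_j\sigma^j$ are jet expressions. So the coefficients of the other terms converge in $C^\infty$ to limits that do not involve $b^+$. Hence $q^+\ge B-C_1$.
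\item Outside $\supp\chi_2$ we have $q^+=c(\Psi)>0$.
\end{itemize}
For large $B$ we get $q^+\ge-Ch^\beta$, with $C$ independent of $\nu$.

\smallskip\noindent\textit{Step 3. Comparison.}
We use the maximum principle for Hermitian metrics, as in \cite{CS,B2}. The metric $G=e^{-2Ch^\beta t(1-t)}G^-$ has nonpositive curvature. The holomorphic section $f(\tau)=\sum_ja_je^{\tau\lambda_j/2}f_j$ has constant $N_t$-norm. The function $G(f(\tau))$ is bounded and subharmonic on $S$, and on $\partial S$ it is at most $\sum|a_j|^2$. Hence $G_t\le N_t$.

Similarly, $e^{2Ch^\beta t(1-t)}\int|f|^2e^{-\Psi}$ has nonnegative curvature, so its dual has nonpositive curvature. The same argument, applied to the duals, shows that this metric is at least $e^{-6\nu}N_t$. We let $\nu\to0$.
\end{proof}

For a smooth geodesic $G^+=G^-$ is the form \eqref{Gu}, so Theorem \ref{B} is proved.

\section{Proof of the Main Theorem and Applications}

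\subsection{Proof of Theorems \ref{C} and \ref{A}(i)}\label{proofC}
It suffices to prove Theorem \ref{C}. Its first assertion is Lemma \ref{growth}. Put
\[
w_k=k(\varphi^{(k)}-\varphi),\qquad K(x,t)=\sum_je^{t\lambda_j}|f_j(x)|^2\quad(t\in\RR).
\]

\smallskip\noindent\textit{Step 1. The expansion.}
Let $(x,t)\in\KK$. On the coordinate ball of radius $\varepsilon$ about $x$, the forms $G_t^\pm$ have the same density as \eqref{Gu}. Let $K_1$ and $K_{1/2}$ be the values at $x$ of the Bergman functions of this ball and of the concentric ball of half the radius.

Remove the affine part of $\Phi$ at $x$ by a change of frame, and dilate the ball to unit size. The weight becomes $p\psi+u$, with $p=k\epsilon_*^2$ and $\epsilon_*=\varepsilon$, that is, $p=h^{-2\eta}$. By Theorem \ref{weight}(a), the dilated functions satisfy the hypotheses of (B1). By the homogeneity of the $c_m$, we get $K_{1/2}=(1+O(h^\infty))K_1$ and
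\begin{equation}\label{localK}
\log K_1=n\log\frac k{2\pi}+k\Phi+u+R(u)+O(h^\beta),
\end{equation}
where $R=\sum_{1\le m<M}k^{-m}c_m$ is admissible.

By restriction, $K_{G_t^-}(x)\le K_1$. For the opposite bound, take a holomorphic function of norm $1$ on the ball that attains $K_1$. Its squared norm on the half ball is at least $K_1/K_{1/2}=1-O(h^\infty)$. Multiply it by a cutoff equal to $1$ on the half ball, and correct the product to an element of $E_k$ by H\"ormander's estimate for $\Psi^+(\cdot,t)$, whose curvature is at least $\omega$. The correction has norm $O(h^\infty)$. It is holomorphic on the half ball, so its value at $x$ is $O(h^\infty)K_1^{1/2}$. Therefore $K_{G_t^+}(x)\ge(1-O(h^\infty))K_1$.

Theorem \ref{compare} now gives $\log K(x,t)=\log K_1+O(h^\beta)$. By \eqref{localK} and Theorem \ref{weight}, the expansion \eqref{expansion} holds on $\KK$, with $v_j=u_j+R^{[j]}$ and $v_0=u_0$. The coefficients of an asymptotic expansion are unique, so the $v_j$ do not depend on $\KK$.

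\smallskip\noindent\textit{Step 2. Reflection at the endpoints.}
For the section $e_x$ of (B2) we have the exact identity
\[
K(x,-t)=\sum_je^{-t\lambda_j}|f_j(x)|^2=N_t(e_x).
\]
Let $x$ lie in a compact subset of $T$. Then for all $y\in X$ and $t\in[0,1]$,
\[
\varphi(y,t)-\varphi_0(y)\ge t\dot\varphi(x,0)-Ct\,d(x,y).
\]
For $y$ near $x$ this follows from convexity in $t$, and for the other $y$ from $\Phi\ge\underline\Phi$. Theorem \ref{compare} gives $N_t(f)\le C\int|f|^2e^{-k\Phi(\cdot,t)}\omega^n$. Hence, by (B2), for $0\le t\le ch$ with $c$ small,
\begin{equation}\label{reflect}
K(x,-t)\,e^{-k\Phi(x,0)+kt\dot\varphi(x,0)}\le Ck^{2n}\int_Xe^{(Ckt-c_0/h)d(x,y)}\,\omega^n(y)\le Ck^n .
\end{equation}
The same argument applies at $t=1$.

\smallskip\noindent\textit{Step 3. Derivative estimates.}
Fix a point of $\KK$. Let $\ell$ be a holomorphic affine function of $(z,\tau)$ whose real part is the first-order Taylor polynomial of $\Phi$ there. The map
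\[
F(z,\tau)=e^{-k\ell/2}\big(e^{\tau\lambda_j/2}f_j(z)\big)_j
\]
is holomorphic. By Step 1 and \eqref{reflect}, $|F|^2\le Ck^n$ on a full ball in $\CC^{n+1}$ of radius comparable to $h$ about the point. We have
\[
e^{w_k}=(2\pi/k)^n|F|^2e^{-k(\Phi-\re\ell)},
\]
and $w_k$ is bounded. Cauchy's estimates therefore give $\|w_k\|_{C^m}\le C_mh^{-m}$ on $\KK$, for every $m$.

Now work on a coordinate box in $\TT$. Smooth each $v_j$ at scale $h$, and let $\tilde w_k$ be the resulting sum of the terms $k^{-j}v_j$, $2j<\beta$. Then $|w_k-\tilde w_k|\le Ch^\beta$, and $\|\tilde w_k\|_{C^r}\le Ch^{-(r-\beta)_+}$ for all $r$. Interpolation between $C^0$ and $C^m$ gives
\[
\|w_k-\tilde w_k\|_{C^r}\le Ch^{\beta(1-r/m)-r}.
\]
This is \eqref{rate} with $\beta(1-r/m)$ in place of $\beta$. Since $m$ and $\beta<\pi/\Lambda$ are arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{A}(ii)}
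We fix the symplectic form and the Hamiltonian, and solve for the complex structure. On $X=S^2$ take a Morse function $H$ with exactly one saddle. Choose an area form $\omega$ of total area $2\pi$ that equals $dx\wedge dy$ in Morse charts. We choose these charts so that, up to a constant, $H=\lambda xy$ at the saddle and $H=\pm(x^2+y^2)$ at the extrema. Define $\xi$ by $\iota_\xi\omega=dH$, and let $X^\circ=\{\xi\ne0\}$.

The exponent \eqref{Lambda} of this flow is $\lambda$. Indeed, it is the largest Lyapunov exponent of an ergodic measure \cite{Sc}. Such a measure is carried by a fixed point or a periodic orbit, and only the saddle has a nonzero exponent.

\smallskip\noindent\textit{Step 1. A smooth geodesic with this flow.}
Consider families $\vartheta_t$ of complex $1$-forms on $X^\circ$ with
\begin{equation}\label{theta}
\vartheta(\xi)=1,\qquad(\partial_t+iL_\xi)\vartheta=0,
\end{equation}
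where $L_\xi$ is the Lie derivative. Write $\frac i2\vartheta\wedge\bar\vartheta=m\,\omega$. Replacing $\vartheta$ by $\vartheta+F\,dH$ replaces $m$ by $m+\im F$.

Near each critical point there is a solution $d\zeta_t/\xi(\zeta_t)$ with $m>0$. At an extremum we take $\zeta_t=x+iy$. At the saddle we take
\[
\zeta_t=e^{-i\lambda(t-1/2)}x+ie^{i\lambda(t-1/2)}y,\qquad \tfrac i2d\zeta_t\wedge d\bar\zeta_t=\cos\big(\lambda(2t-1)\big)\,\omega ,
\]
and the cosine is positive on $[0,1]$ because $\lambda<\pi/2$.

By a partition of unity, choose $\vartheta^0$ with $\vartheta^0(\xi)=1$ that equals these models near the critical points. Then $(\partial_t+iL_\xi)\vartheta^0=E\,dH$, where $E$ is smooth and vanishes near the critical points. Extend $E$ to a smooth function with compact support on $X\times\RR$, and set
\[
F_1(p,t)=-\frac1{2\pi}\iint\frac{e^{(t'+is')^2}}{t'+is'}\,E(\gamma_{-s'}p,t-t')\,dt'\,ds' .
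\]
The kernel has Gaussian decay in $s'$, and the derivatives of the flow grow at most exponentially. So $F_1$ is smooth, and it satisfies $(\partial_t+i\xi)F_1=-E$.

For a large constant $C$, the form $\vartheta=\vartheta^0+(F_1+iC)\,dH$ solves \eqref{theta} with $m>0$. Near a critical point it is proportional to $d\zeta_t+(F_1+iC)\,\xi(\zeta_t)\,dH$, which is smooth and equals $d\zeta_t$ at that point. Hence $\vartheta_t$ spans the $(1,0)$-forms of a smooth family of $\omega$-compatible complex structures $J_t$ on all of $X$. For the corresponding metrics, $a:=|\xi|^2=1/m$.

The vector field $J_t\xi-i\xi$ has type $(0,1)$. By \eqref{theta},
\[
(\partial_t+L_{J_t\xi})\vartheta=\iota_{J_t\xi-i\xi}\,d\vartheta ,
\]
which is a multiple of $\vartheta$. So the flow $\psi_t$ of $J_t\xi$ satisfies $\psi_t^*J_t=J_0$. On $(X,J_0)\cong\PP^1$ we then have $\frac d{dt}\psi_t^*\omega=2i\ddb(H\circ\psi_t)$. Put
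\[
\varphi(\cdot,t)=2\int_0^tH\circ\psi_{t'}\,dt' .
\]
Then $\omega_t=\psi_t^*\omega>0$ and $\ddot\varphi=2a\circ\psi_t=\frac12|d\dot\varphi|^2$. Thus $\varphi$ is a smooth geodesic. Its flow is $\gamma_s$, and $z_t=\psi_t^{-1}$.

In dimension one, $a=2g|V|^2$, and $V$ is holomorphic along the leaves. By \eqref{logdet}, in foliated coordinates,
\begin{equation}\label{mua}
|\mu|^2=\LL\log a\qquad\text{on }X^\circ\times[0,1].
\end{equation}

\smallskip\noindent\textit{Step 2. A singularity of $v_0$.}
Let $p_1=(x_1,0)$, with $x_1>0$ small, be a point of an unstable separatrix. Let $F_0\ge0$ be a bump function at $p_1$ whose support misses the critical points and the other unstable separatrix. Put
\[
F(p,t)=c\int_\RR e^{(t-is')^2}F_0(\gamma_{s'+b}\,p)\,ds',\qquad c\in\CC,\quad b\in\RR .
\]
Then $F$ is smooth and $\bar ZF=0$. It has Gaussian decay along the leaf of $p_1$, and it vanishes on the other separatrix.

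For small real $\nu$, the form $\vartheta+\nu F\,dH$ defines, as in Step 1, a smooth geodesic on $\PP^1$ with the same flow. Let $v_0^\nu$ be its first coefficient in \eqref{expansion}, in foliated coordinates, and put $U=\log(1+\nu a\im F)$. By \eqref{mua} and Theorem \ref{C},
\[
2(v_0^\nu-v_0^0)=-\GG\LL U=\mathcal PU-U ,
\]
where $\mathcal PU$ is the Poisson integral, on each leaf, of the boundary values of $U$. Write $U_j(s)=U(\gamma_sp_1,j)$ and $a_j(s)=a(\gamma_sp_1,j)$ for $j=0,1$. By dominated convergence, as $s\to-\infty$,
\[
\mathcal PU(\gamma_sp_1,\tfrac12)=\int_\RR\frac{U_0(s')+U_1(s')}{2\cosh\pi(s-s')}\,ds'=\big(I(\nu)+o(1)\big)e^{\pi s},
\]
where $I(\nu)=\int e^{-\pi s'}(U_0+U_1)\,ds'$.

We claim that $I'(0)\ne0$ for some $b$ and $c$. Let $A(t+is)=e^{i\pi(t+is)}F(\gamma_sp_1,t)$ for $b=0$ and $c=1$. This is a nonzero holomorphic function with Gaussian decay in $s$. If the claim fails, then
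\[
\int_\RR\big[A(is+ib)\,a_0(s)-A(1+is+ib)\,a_1(s)\big]\,ds=0\qquad\text{for all }b\in\RR .
\]
The separatrix is homoclinic, so $a_0$ and $a_1$ are positive and integrable. By Cauchy's theorem,
\[
\int A(1+is)e^{-iqs}\,ds=e^q\int A(is)e^{-iqs}\,ds ,
\]
and the last integral is a nonzero entire function of $q$. Taking the Fourier transform in $b$, we get $\hat a_0(-q)=e^q\hat a_1(-q)$ for all real $q$. This is impossible, because $|\hat a_0|$ and $|\hat a_1|$ are even and do not vanish near $0$. The claim follows.

We may therefore fix $b$, $c$ and a small $\nu$ with $I(\nu)\ne0$. In the saddle chart, $\gamma_sp_1=(e^{\lambda s}x_1,0)$ for $s\le0$. On the axis $y=0$, at $t=\frac12$, the function $2(v_0^\nu-v_0^0)$ thus equals $(I(\nu)+o(1))(x/x_1)^{\pi/\lambda}$ as $x\downarrow0$, and it vanishes for $x<0$. It belongs to no $C^{\beta'}$ with $\beta'>\pi/\lambda$. So for at least one of the two geodesics,
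\begin{equation}\label{rough}
v_0(\cdot,\tfrac12)\notin C^{\beta'}(\PP^1)\qquad\text{for every }\beta'>\pi/\lambda .
\end{equation}

\smallskip\noindent\textit{Step 3. Conclusion.}
Take a geodesic that satisfies \eqref{rough}, and suppose that $\varphi^{(k)}(\cdot,\frac12)$ is bounded in $C^r$ for some $r>2+\pi/\lambda$. Then $\|w_k\|_{C^r}\le Ck$ on this slice. Choose $\beta<\pi/\lambda$ and $\beta'$ such that
\[
\frac\pi\lambda<\beta'<\frac{r\beta}{2+\beta}.
\]
By \eqref{expansion}, there is a fixed linear combination $y_k$ of finitely many of $w_k,w_{2k},w_{4k},\dots$ in which the terms $k^{-j}v_j$ with $j\ge1$ cancel. It satisfies $y_k=v_0+O(k^{-\beta/2})$ and $\|y_k\|_{C^r}\le Ck$. By interpolation,
\[
\|y_{2k}-y_k\|_{C^{\beta'}}\le Ck^{-\frac\beta2(1-\frac{\beta'}r)+\frac{\beta'}r},
\]
and the exponent is negative. Summing over $k=2^i$ gives $v_0(\cdot,\frac12)\in C^{\beta'}$, which contradicts \eqref{rough}. \qed

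\subsection{Geometric applications}\mbox{}

\smallskip\noindent\textbf{On curvature.}
Along any smooth geodesic, the Bergman forms $\omega+i\ddb\varphi^{(k)}(\cdot,t)$ converge to $\omega_t$ at the rate $1/k$, and their curvature tensors converge uniformly on $X\times[0,1]$. The examples with $\lambda>\pi/3$ show that the third derivatives of these forms need not stay bounded.

\smallskip\noindent\textbf{On toric manifolds.}
Let $(X,L)$ and the endpoints be toric. The geodesic is then smooth \cite{Gu}, and its initial velocity is a smooth function of the moment map. The flow $\gamma_s$ translates each torus orbit, at a speed that depends smoothly on the moment map. So $d\gamma_s$ grows at most linearly, and $\Lambda=0$. By Theorem \ref{C}, all the $v_j$ are smooth and \eqref{expansion} holds to every order. Interpolating with the bounds \eqref{rate}, we obtain
\[
\varphi^{(k)}\sim\varphi+\sum_{j\ge0}k^{-1-j}v_j\qquad\text{in }C^\infty(X\times[0,1]).
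\]
This strengthens the $C^2$ convergence theorem of \cite{SZ2}, and it includes the toric divisors.

\smallskip\noindent\textbf{On weak geodesics.}
Let $\varphi$ be a smooth geodesic. Since $Z\dot\varphi=0$, every band $\{a<\dot\varphi<b\}$ is a union of leaves. Let $\tilde\varphi_0,\tilde\varphi_1\in\HH$ satisfy $\tilde\varphi_i\ge\varphi_i$, with equality on the two end slices of the band. They are otherwise arbitrary, and the weak geodesic $\tilde\varphi$ between them is not assumed to be smooth.

We argue as in \cite{Y}. Since $\varphi$ is a subsolution for the new data, $\tilde\varphi\ge\varphi$. On each leaf of the band, $\tilde\varphi-\varphi$ is bounded and subharmonic with zero boundary values. Hence $\tilde\varphi=\varphi$ on the band, and every strictly smaller nonempty band is a regular tube for $\tilde\varphi$. By Theorem \ref{C}, the Bergman geodesics from $\tilde\varphi_0$ to $\tilde\varphi_1$ converge in $C^4$ on compact subsets of the band.

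\end{document}
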